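\documentclass[leqno,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MI}{MI}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cZ{\mathcal{Z}}
\def\cG{\mathcal{G}}
\def\be{\mathbf{e}}
\newcommand{\Hg}{\mathrm{H}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{con}[lem]{Conjecture}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{Giant Cycles in Ising Lattice Gauge Theory:\\ Deconfinement in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the mean-field prediction for the phase transition of Ising lattice gauge theory on $\Z^d$ when $d$ is large. There is an explicit constant $b_c\approx 2.755$ such that, at inverse temperature $b/(2d)$, Wilson loops obey an area law if $b<b_c$ and a perimeter law if $b>b_c$. The same constant marks the appearance of giant $2$-cycles in the associated random plaquette complex on the torus, and we reach Wilson loops through this complex. We also prove that in every sufficiently large dimension the model has a first-order transition, at inverse temperature $(b_c+o(1))/(2d)$.
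\end{abstract}

\section{Introduction}

Ising lattice gauge theory was introduced by Wegner \cite{Weg} as a model with a phase transition but no local order parameter. It is the simplest of the lattice gauge theories that Wilson \cite{Wil} proposed for the study of quark confinement. A sign is placed on each link of $\Z^d$, and the four signs around a plaquette interact. The phases are told apart by the expected product of the signs along a large loop. At small inverse temperature $\beta$ this expectation decays exponentially in the enclosed area (confinement), and at large $\beta$, for $d\ge3$, it decays exponentially in the perimeter (deconfinement).

For $d=3$ the transition is dual to that of the Ising model. For $d\ge4$ it is expected to be of first order. Mean-field theory \cite{Wil,BDI,DZ} predicts this, and places the transition at $\beta\approx2.755/(2d)$ when $d$ is large. The prediction rests on a nonzero mean for the link variables, which gauge invariance forbids \cite{Eli}, and the mean-field free energy by itself says nothing about large loops. As far as we know, the order of the transition has not been established in any dimension $d\ge4$, and its location has not been determined even up to a constant factor.

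We approach the problem through \emph{homological percolation}, introduced by Bobrowski and Skraba \cite{BS}. Their idea is to place a random set in a torus and to call a cycle \emph{giant} if it is nontrivial in the homology of the torus. By duality, giant cycles of codimension one can then be produced by excluding giant loops in the complement. We apply this idea to a random set of plaquettes that represents the gauge theory. Giant $2$-cycles have no boundary, so we can count them using the free energy alone, and this yields the area law. For the perimeter law we coarse-grain the model onto a three-dimensional sublattice, where the duality applies.

Our results say that for an explicit constant $b_c\approx2.755$ and all large $d$:
\begin{itemize}
\item[(a)] If $2d\beta=b<b_c$, giant $2$-cycles are absent with high probability, and the area law holds.
\item[(b)] If $2d\beta=b>b_c$, all giant $2$-cycles are present with high probability, and the perimeter law holds.
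\item[(c)] The mean plaquette energy jumps at a point $\beta_d$, and $2d\beta_d\to b_c$.
\end{itemize}
We do not prove that the area law ends exactly at $\beta_d$ for fixed $d$.

\paragraph{Related work.}
The area law at small $\beta$ is due to Osterwalder and Seiler \cite{OS}. The comparison of Durhuus and Fr\"ohlich \cite{DF} with a spin system in dimension $d-1$ gives it for $2d\beta<1$. The perimeter law at large $\beta$ follows from the case $d=3$ by Griffiths' inequalities, but the resulting bound does not tend to zero with $d$. Sharp deconfinement transitions in codimension two, which include the case $d=3$, are treated in \cite{DS2}. For $d=4$, a first-order transition was observed numerically in \cite{CJR}. First-order transitions have been proved for $q$-state Potts gauge theories with $q$ large \cite{KS,LMR}, by methods that do not reach $q=2$.

Duncan, Kahle and Schweinhart \cite{DKS} located the threshold for giant cycles of independent plaquettes in the middle dimension. This was extended to Potts gauge theories in \cite{DS1}, and to Voronoi percolation in \cite{SS}. These results rely on self-duality, and they do not give the area law or the perimeter law. Cycles that wind around a torus were used to study the high-temperature expansion of the Ising model in \cite{HKK}.

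For spin systems, Biskup and Chayes \cite{BC} showed that a first-order mean-field transition persists in high dimensions. We follow their plan of exhibiting a forbidden interval of values. Their main input is the infrared bound \cite{FSS} for the spins, which does not apply to a plaquette interaction. We replace it by an inequality for gauge-invariant observables, based on monotonicity properties taken from \cite{ADC}. Other borrowed tools are credited where they are used.

\section{Preliminaries}

\subsection{Homology}

Let $X$ be one of the following cubical complexes: the lattice $\Z^d$, a box (a translate of $\{1,\ldots,n\}^d$), or the torus $\T^d_L=(\Z/L\Z)^d$, where $n,L\ge4$. We write $X^k$ for its set of $k$-cells, and call the $1$-cells \emph{links} and the $2$-cells \emph{plaquettes}. Coefficients are in $\F_2$, so a chain is a finite set of cells and addition is symmetric difference. For a set of plaquettes $\omega$, let $\cZ(\omega)$ be the space of $2$-cycles contained in $\omega$. A $1$-chain $\gamma$ \emph{bounds in} $\omega$ if $\gamma=\partial c$ for a chain $c\subset\omega$.

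In a box, every $1$-cycle and every $2$-cycle is a boundary. The group $\Hg_2(\T^d_L)$ has a basis consisting of the $\binom d2$ coordinate $2$-tori. Following \cite{BS}, a $2$-cycle is \emph{giant} if its class in $\Hg_2(\T_L^d)$ is nonzero, and we consider the events
\[
E_2:=\{\cZ(\omega)\to\Hg_2(\T^d_L)\text{ is nonzero}\},\qquad
A_2:=\{\cZ(\omega)\to\Hg_2(\T^d_L)\text{ is onto}\}.
\]
A giant cycle projects with odd degree onto some coordinate $2$-torus, so it has at least $L^2$ plaquettes.

\subsection{Ising lattice gauge theory}

Let $X$ be a box or a torus. For $\sigma\in\{\pm1\}^{X^1}$ and a $1$-chain $\gamma$, put $\sigma_\gamma=\prod_{e\in\gamma}\sigma_e$, and abbreviate $\sigma_p=\sigma_{\partial p}$. For $\beta>0$ define
\[
Z_X(\beta):=2^{-|X^1|}\sum_\sigma\exp\Big(\beta\sum_{p\in X^2}\sigma_p\Big),
\]
and let $\av{\cdot}_{X,\beta}$ be the corresponding Gibbs expectation.

Griffiths' inequalities (see \cite{FV}) state that $\av{\sigma_\gamma}\ge0$ and $\Cov(\sigma_\gamma,\sigma_{\gamma'})\ge0$ for any nonnegative couplings. Hence $\av{\sigma_\gamma}_{X,\beta}$ increases with $\beta$ and with the box $X$. The limit along boxes increasing to $\Z^d$ is denoted $\av\cdot_\beta$, and it is invariant under the symmetries of $\Z^d$. The mean plaquette energy is $u(\beta):=\av{\sigma_p}_\beta$. Along these boxes, $|X^2|^{-1}\log Z_X(\beta)$ converges to the free energy $\int_0^\beta u$.

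\subsection{The plaquette random-cluster model}

Throughout, $t=\tanh\beta$. On a box or a torus $X$, the plaquette random-cluster measure \cite{HS,DS1} is
\[
\phi_X(\omega)\propto\Big(\frac t{1-t}\Big)^{|\omega|}|\cZ(\omega)|,\qquad\omega\subset X^2 .
\]
Plaquettes in $\omega$ are called \emph{open}. We need the following known properties; see \cite{HS,DS1}, and \cite{GJ} for the graph version of the last one.

\begin{prop}\label{prop:rcm}
\begin{enumerate}
\item[(i)] The measure $\phi_X$ satisfies the FKG inequality. Given all other plaquettes, a plaquette is open with probability $t$ or $2t/(1+t)$. If $Y\subset X$ is a box, then given the plaquettes outside $Y$, the law of $\omega\cap Y^2$ stochastically dominates $\phi_Y$.
\item[(ii)] One can couple $\omega\sim\phi_X$ with $\sigma\sim\av\cdot_{X,\beta}$ so that, for every $\gamma$, the conditional mean $\E[\sigma_\gamma\mid\omega]$ is $1$ if $\gamma$ bounds in $\omega$ and $0$ otherwise.
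\item[(iii)] Let $\omega\sim\phi_X$, and let $\Sigma$ be uniform in $\cZ(\omega)$. Then $\Sigma$ has law $\P_t(\Sigma)=t^{|\Sigma|}/\Xi(t)$ on $\cZ(X^2)$, where $1\le\Xi(t)\le Z_X(\beta)$. Given $\Sigma$, the plaquettes outside $\Sigma$ are open independently with probability $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Adding a plaquette $p\notin\omega$ doubles $|\cZ(\omega)|$ if $\partial p$ bounds in $\omega$, and leaves it unchanged otherwise. This condition is increasing in $\omega$, so (i) follows from the FKG and Holley criteria.

For (ii), sample $\sigma$ and open each plaquette with $\sigma_p=1$ independently with probability $1-e^{-2\beta}$. Given $\omega$, the configuration $\sigma$ is uniform on the group $\{\sigma:\sigma_p=1\text{ for all }p\in\omega\}$. This group has $2^{|X^1|-|\omega|}|\cZ(\omega)|$ elements, and $(e^{2\beta}-1)/2=t/(1-t)$, so $\omega\sim\phi_X$. The character $\sigma_\gamma$ is trivial on the group exactly when $\gamma$ bounds in $\omega$.

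For (iii), the pair $\Sigma\subset\omega$ has weight $(t/(1-t))^{|\omega|}$, which gives both laws. Expanding $e^{\beta\sigma_p}=(1+t\sigma_p)\cosh\beta$ gives $Z_X(\beta)=(\cosh\beta)^{|X^2|}\,\Xi(t)$.
\end{proof}

\section{Main result}

For $|m|\le1$ let $I(m)=\frac{1+m}2\log(1+m)+\frac{1-m}2\log(1-m)$, and define
\[
b_c:=\inf_{0<m\le1}\frac{4I(m)}{m^4}\approx2.755 .
\]
Let $\gamma_{R,T}$ be the boundary of an $R\times T$ rectangle in a coordinate plane.

\begin{thm}\label{thm:main}
For each $b\in(0,\infty)\setminus\{b_c\}$ there is $d_0$ such that the following holds for $d\ge d_0$ and $\beta=b/(2d)$.
\begin{enumerate}
\item[(a)] If $b<b_c$, there is $\kappa=\kappa(b)>0$ such that for all $L\ge4$ and $R,T\ge1$,
\[
\phi_{\T_L^d}(E_2)\le d^2L^de^{-\kappa L^2}
\qquad\text{and}\qquad
\av{\sigma_{\gamma_{R,T}}}_\beta\le e^{-\kappa RT}.
\]
\item[(b)] If $b>b_c$, there is $C=C(b,d)<\infty$ such that for all large $L$ and all $R,T\ge1$,
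\[
\phi_{\T_L^d}(A_2)\ge1-d^2L^32^{-L}
\qquad\text{and}\qquad
\av{\sigma_{\gamma_{R,T}}}_\beta\ge e^{-C(R+T)}.
\]
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] For every large $d$ there is $\beta_d$ with $u(\beta_d+)-u(\beta_d-)\ge1/2$, and $2d\beta_d\to b_c$. In particular, the free energy is not differentiable at $\beta_d$.
\end{enumerate}
\end{thm}

Let $\beta_{\rm area}(d)$ be the supremum of the $\beta$ at which the area law in (a) holds for some $\kappa>0$. Let $\beta_{\rm per}(d)$ be the infimum of the $\beta$ at which the perimeter law in (b) holds for some $C$. Wilson loop expectations increase with $\beta$, so the theorem gives
\[
\lim_{d\to\infty}2d\,\beta_{\rm area}(d)=\lim_{d\to\infty}2d\,\beta_{\rm per}(d)=\lim_{d\to\infty}2d\,\beta_d=b_c .
\]

The theorem also shows that for independent plaquettes, the threshold for giant $2$-cycles has order $1/d$. The upper bound for this threshold in \cite{DKS} does not tend to zero with $d$.

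\begin{cor}
Open the plaquettes of $\T_L^d$ independently with probability $a/(2d)$, and let $d$ be large in terms of $a$. As $L\to\infty$, we have $\P(E_2)\to0$ if $a<b_c$, and $\P(A_2)\to1$ if $a>2b_c$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:rcm}(i), $\phi_{\T^d_L}$ lies stochastically between the product measures of densities $t$ and $2t$. Apply the theorem with $b\in(a,b_c)$ in the first case, and with $b\in(b_c,a/2)$ in the second.
\end{proof}

For fixed $d$, Theorem \ref{thm:main} leaves a window of width $o(1/d)$. We expect that it contains a single transition.

\begin{con}\label{conj}
For all large $d$ we have $\beta_{\rm area}(d)=\beta_d=\beta_{\rm per}(d)$.
\end{con}

\section{Proofs}

We first find the limit of the free energy and of the local statistics as $d\to\infty$. The free energy is enough for part (a). Part (b) combines the local statistics with duality, and part (c) combines them with reflection positivity.

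\subsection{The mean-field limit}

Put $g_b(m)=bm^4/4-I(m)$ and $\Phi(b)=\max g_b$, and let $M(b)$ be the set of maximizers in $[0,1]$.

\begin{lem}\label{lem:max}
We have $2<b_c<3$. If $b<b_c$ then $M(b)=\{0\}$ and $\Phi(b)=0$, and if $b>b_c$ then $0\notin M(b)$. For every $b$, we have $M(b)\subset\{0\}\cup(0.9,1]$.
\end{lem}

\begin{proof}
The Taylor series gives $I(m)\ge m^2/2+m^4/12$, and $I(1)=\log2<0.7$. This proves the first claim, and the second follows from the definition of $b_c$. If $0<m\le0.9$, then $4I(m)/m^4\ge2/0.81+1/3>2.8$. Were such an $m$ a maximizer, $g_b(m)\ge0$ would force $b>2.8$. But then $g_b(m)<(b-2.8)/4<g_b(1)$.
\end{proof}

Let $\theta=1$ if $X$ is a torus, and $\theta=1-1/n$ if $X$ is a box of side $n$. Then $|X^k|=\binom dk\theta^k|X^0|$. We identify each $k$-cell with $[0,1]^k$, preserving the order of the coordinates. Let $\pi_m$ be the law of the plaquette variables of $[0,1]^k$ when its links are independent signs of mean $m$.

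\begin{prop}\label{prop:mf}
Let $d\to\infty$ along a sequence. Let $X=X(d)$ be any tori or boxes, and let $\beta=\beta(d)$ satisfy $2d\theta\beta\to b\in(0,\infty)$. Then:
\begin{enumerate}
\item[(i)] $|X^1|^{-1}\log Z_X(\beta)\to\Phi(b)$.
\item[(ii)] Fix $k\ge2$, and let $Q$ be a uniformly random $k$-cell, independent of $\sigma$. Every subsequential limit of the law of $(\sigma_p)_{p\subset Q}$ is a mixture of the laws $\pi_m$ with $m\in M(b)$.
\end{enumerate}
\end{prop}

The proof uses the pinning argument of \cite{Mon,RT}, which was applied to free energies in \cite{JKR}. Pinning also breaks the gauge symmetry, so that conditional link means can be nonzero.

\begin{proof}
We write $\Ent$ for Shannon entropy and $\MI$ for mutual information. Let $U$ contain each link independently with probability $s$, independently of $\sigma$ and $Q$. For links $e\ne f$ put
\[
i_s(e,f):=\E_U\MI(\sigma_e;\sigma_f\mid\sigma|_{U\setminus\{e,f\}}).
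\]
Differentiating with respect to the density of $U$ gives
\[
-\frac{d}{ds}\,\E_U\Ent(\sigma_e\mid\sigma|_{U\setminus\{e\}})=\sum_{f\ne e}i_s(e,f).
\]
Let $\tau=1/\log d$. The entropy lies in $[0,\log2]$, so we may fix $s\in[\tau,2\tau]$ with
\begin{equation}\label{eq:pin}
\sum_{e}\sum_{f\ne e}i_s(e,f)\le|X^1|/\tau .
\end{equation}
Let $m_e$ be the conditional mean of $\sigma_e$ given $U$ and $\sigma|_U$.

We first show that the links $e_1,\ldots,e_N$ of $Q$, where $N=k2^{k-1}$, are nearly independent under this conditioning. Given $\sigma|_{U\setminus Q}$, consider the relative entropy of their joint law with respect to the product of its marginals. By the chain rule, its average over $\sigma|_{U\setminus Q}$ is
\begin{equation}\label{eq:chain}
\sum_{i<j}\MI(\sigma_{e_j};\sigma_{e_i}\mid\sigma_{e_1},\ldots,\sigma_{e_{i-1}},\sigma|_{U\setminus Q}).
\end{equation}
Any given value of $U\cap Q$ has probability at least $\tau^N$. So the $(i,j)$ term, averaged over $U$, is at most $\tau^{-N}i_s(e_j,e_i)$. Two distinct links lie together in at most $(2d)^{k-2}$ cells of dimension $k$. Hence $(e_j,e_i)$ takes any given value with probability $O(1/(d|X^1|))$. By \eqref{eq:pin}, the mean of \eqref{eq:chain} is $O(\tau^{-N-1}/d)=o(1)$. Also, $U\cap Q=\emptyset$ with probability $1-o(1)$. Pinsker's inequality now gives:
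\begin{equation}\label{eq:prod}
\begin{minipage}{0.85\textwidth}
the mean total variation distance between the law of $\sigma|_Q$ given $(U,\sigma|_U)$ and the product law with means $(m_e)_{e\subset Q}$ tends to $0$.
\end{minipage}
\end{equation}

Next we estimate the free energy. We have
\begin{align*}
\log Z_X&=\beta\sum_p\av{\sigma_p}_{X,\beta}+\Ent(\sigma)-|X^1|\log2,\\
\Ent(\sigma)&\le2\tau|X^1|+\sum_e\big(\log2-\E I(m_e)\big),
\end{align*}
where the second line follows by conditioning on $\sigma|_U$ and using subadditivity. Note that $\beta|X^2|/|X^1|\to b/4$. By \eqref{eq:prod} with $k=2$, we may replace each $\av{\sigma_p}_{X,\beta}$ by $\E\prod_{e\in\partial p}m_e$, at a total cost $o(|X^1|)$. Put
\[
\Delta_p:=\frac14\sum_{e\in\partial p}m_e^4-\prod_{e\in\partial p}m_e\ge0 .
\]
Let $n_e$ be the number of plaquettes containing $e$. For a uniform link, $n_e$ is a sum of $d-1$ independent variables with values in $\{1,2\}$ and mean $2\theta$. Thus $\beta n_e\to b$ in mean, and we obtain
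\begin{equation}\label{eq:upper}
\log Z_X\le\E\Big[\sum_eg_b(m_e)-\beta\sum_p\Delta_p\Big]+o(|X^1|).
\end{equation}
Conversely, the Gibbs variational principle, applied to independent links of mean $m$, gives $\log Z_X\ge\beta|X^2|m^4-|X^1|I(m)$. This proves (i).

Comparing (i) with \eqref{eq:upper}, both $\Phi(b)-g_b(m_e)$ and $\Delta_p$ tend to $0$ in mean, for uniform $e$ and $p$. The same holds for each link and plaquette of $Q$, since its law is at most a constant times the uniform law. Consider a limit in law of $(m_e)_{e\subset Q}$. By the equality case of the inequality of arithmetic and geometric means, all the $|m_e|$ equal a common random value $m\in M(b)$. If $m>0$, the signs of the $m_e$ have product $1$ around every plaquette. Multiplying the links by these signs makes all the means equal to $m$, and leaves the plaquette variables unchanged. Together with \eqref{eq:prod}, this proves (ii).
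\end{proof}

\begin{rem}\label{rem:inf}
Part (ii) also holds for $\av\cdot_\beta$ and a fixed $k$-cell, when $2d\beta\to b$. Indeed, for fixed $d$, the law on a random cell of a box converges to the infinite-volume law as the side grows, by monotonicity. We can therefore apply the proposition to boxes whose sides grow fast enough with $d$.
\end{rem}

\subsection{No giant cycles, and the area law}

Call two plaquettes adjacent if they share a link. The connected components of a $2$-cycle are then $2$-cycles. We bound their total weight by comparing it with a sum of probabilities, as in Kesten's bound on the number of lattice animals \cite{Kes}.

\begin{lem}\label{lem:count}
For $b<b_c$ there is $\kappa>0$ such that for large $d$, all $L\ge4$, and every plaquette $p$ of $\T_L^d$,
\[
\sum_{c\ni p}(e^\kappa t)^{|c|}\le1,\qquad t=\tanh\frac b{2d},
\]
where the sum runs over connected $2$-cycles $c$.
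\end{lem}

\begin{proof}
Let $X=\T^d_L$. Fix $b<b_1<b_2<b_c$, and put $t_i=\tanh(b_i/2d)$ and $a=\P_{t_1}(p\in\Sigma)$. By symmetry, $a$ does not depend on $p$. Jensen's inequality and Proposition \ref{prop:rcm}(iii) give
\[
a|X^2|\log\frac{t_2}{t_1}\le\log\frac{\Xi(t_2)}{\Xi(t_1)}\le\log Z_X\Big(\frac{b_2}{2d}\Big).
\]
By Proposition \ref{prop:mf}(i) and Lemma \ref{lem:max}, the right side is $o(|X^1|)$ uniformly in $L$. Hence $a=o(1/d)$.

Consider $\phi_X$ with parameter $t_1$. For any set $F$ of plaquettes, Proposition \ref{prop:rcm}(iii) gives
\[
\phi_X(\omega\cap F=\emptyset)=(1-t_1)^{|F|}\,\P_{t_1}(\Sigma\cap F=\emptyset).
\]
The FKG inequality on the left side therefore yields $\P_{t_1}(\Sigma\cap F=\emptyset)\ge(1-a)^{|F|}$.

For a connected cycle $c$, let $F(c)$ consist of $c$ and the plaquettes adjacent to it, so that $|F(c)|\le8d|c|$. Removing $c$ is a bijection from the cycles having $c$ as a component to the cycles avoiding $F(c)$. Thus
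\begin{equation}\label{eq:comp}
\P_{t_1}(c\text{ is a component of }\Sigma)=t_1^{|c|}\,\P_{t_1}(\Sigma\cap F(c)=\emptyset),
\end{equation}
which is at least $(t_1(1-a)^{8d})^{|c|}$. For distinct $c\ni p$ these events are disjoint. Since $t_1(1-a)^{8d}/t\to b_1/b$, we may take $\kappa=\frac12\log(b_1/b)$.
\end{proof}

The next lemma builds a giant cycle out of spanning surfaces. It is an FKG analogue of an inequality of Tomboulis and Yaffe \cite{TY}.

\begin{lem}\label{lem:tile}
Let $Y$ be a box containing $\gamma=\gamma_{R,T}$, and let $L$ be a multiple of $RT$ larger than the side of $Y$. Then
\[
\av{\sigma_\gamma}_{Y,\beta}\le\phi_{\T^d_L}(E_2)^{RT/L^2}.
\]
\end{lem}

\begin{proof}
Let $D$ be the rectangle bounded by $\gamma$, and tile a coordinate $2$-torus by $L^2/(RT)$ translates $D_v$ of $D$. Let $Y_v$ be the corresponding translates of $Y$. The event that $\partial D_v$ bounds in $\omega\cap Y_v^2$ is increasing. By Proposition \ref{prop:rcm}, it has probability at least $\av{\sigma_\gamma}_{Y,\beta}$.

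Suppose that all these events occur, with chains $c_v$. Each $c_v+D_v$ is a cycle in a box, hence a boundary. So $\sum_vc_v$ is a cycle in $\omega$ that is homologous to the coordinate torus $\sum_vD_v$, and $E_2$ occurs. The claim follows from the FKG inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Given $\omega\in E_2$, a uniform element $\Sigma$ of $\cZ(\omega)$ is giant with probability at least $1/2$. In that case one of its components is giant, and has at least $L^2$ plaquettes. The identity \eqref{eq:comp}, with $t$ in place of $t_1$, and Lemma \ref{lem:count} give
\[
\phi_{\T^d_L}(E_2)\le2\sum_p\ \sum_{c\ni p,\ |c|\ge L^2}t^{|c|}\le d^2L^de^{-\kappa L^2}.
\]
Letting $L\to\infty$ in Lemma \ref{lem:tile}, we get $\av{\sigma_\gamma}_{Y,\beta}\le e^{-\kappa RT}$. Now let $Y$ increase to $\Z^d$.
\end{proof}

\subsection{Duality}

In $\Z^3$ or $\T^3_L$, view each plaquette as an edge of the dual graph, joining the two cubes that contain it. We need the following cubical form of the duality used in \cite{BS}; compare \cite{ACCFR,DKS}.

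\begin{lem}\label{lem:dual}
Declare each plaquette of $\Z^3$ or $\T_L^3$ good or bad, and suppose that the bad plaquettes contain no infinite dual path. For every $2$-chain $D$, one of the following holds:
\begin{enumerate}
\item[(i)] $D$ differs by a boundary from a chain of good plaquettes;
\item[(ii)] some dual circuit of bad plaquettes contains an odd number of plaquettes of $D$.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails, some linear functional on $2$-chains vanishes on boundaries and on good plaquettes, and equals $1$ on $D$. Let $S$ be the set of plaquettes on which it equals $1$. Then $S$ consists of bad plaquettes, has even degree at each dual vertex, and meets $D$ an odd number of times. Its components are finite, so it is an edge-disjoint union of circuits. One of them satisfies (ii).
\end{proof}

\subsection{Giant cycles, and the perimeter law}

Fix $b>b_c$ and $\beta=b/(2d)$, and fix $n\ge4$ with $(1-1/n)b>b_c$. Identify $\Z^3$ with $\Z^3\times\{0\}^{d-3}$. Only a fraction $O(1/d)$ of its plaquettes are open, so we cannot apply Lemma \ref{lem:dual} to them directly. Instead we replace each link by a majority of short detours, in the spirit of link smearing \cite{APE}.

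Let $K$ be an integer, to be chosen. For a link $e$ of $\Z^3$ and $1\le j\le K$, let $p_j(e)$ be the plaquette spanned by $e$ and the unit vector $\be_{3+j}$. The \emph{staple}
\[
e^{(j)}:=\partial p_j(e)+e
\]
is a path of three links with the same endpoints as $e$. For a plaquette $p$ of $\Z^3$, let $Q(p)$ be the $(K+2)$-cell spanned by $p$ and $\be_4,\ldots,\be_{K+3}$. We will choose a box $Y(p)\supset Q(p)$ of side $n$.

Call $p$ \emph{good} if there are sets $J_e\subset\{1,\ldots,K\}$ with $|J_e|>K/2$, one for each $e\in\partial p$, such that
\[
\sum_{e\in\partial p}e^{(j_e)}\ \text{ bounds in }\omega\cap Y(p)^2\ \text{ for all choices }j_e\in J_e .
\]
This is an increasing event. If it fails, $p$ is \emph{bad}.

\begin{lem}\label{lem:good}
For every $\delta>0$ there is $K$ such that, for large $d$, the boxes can be chosen with $\phi_{Y(p)}(p\text{ is bad})\le\delta$ for all $p$.
\end{lem}

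\begin{proof}
Let $Y$ be a box of side $n$, and let $Q$ be a uniformly random $(K+2)$-cell in it. Let $p$ be the plaquette at the lowest corner of $Q$ spanned by its first two directions. Define staples and goodness using the other $K$ directions of $Q$ and the box $Y$. For $e\in\partial p$ put $S_e=K^{-1}\sum_j\sigma_{e^{(j)}}$, and let
\[
\cG:=\Big\{S_e^2>0.52\text{ for all }e\in\partial p,\ \text{ and }\prod_{e\in\partial p}S_e>0\Big\}.
\]
The quantities $S_e^2$ and $\prod_eS_e$ are averages of variables $\sigma_\gamma$ over $1$-cycles $\gamma$ of $Q$. So $\cG$ depends only on the plaquette variables of $Q$.

If the links are independent with mean $m\ge0.9$, then $S_e$ is an average of $K$ independent signs of mean $m^3\ge0.729>\sqrt{0.52}$. By Chebyshev's inequality, we can fix $K$ so that $\pi_m(\cG^c)\le\delta/52$ for all such $m$. Proposition \ref{prop:mf}(ii) and Lemma \ref{lem:max} then give $\P(\cG^c)\le\delta/26$ for large $d$.

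Couple $\sigma$ with $\omega$ as in Proposition \ref{prop:rcm}(ii). We claim that $\P(\cG^c\mid Q,\omega)\ge1/26$ whenever $p$ is bad. Call two staples of $e$ equivalent if their sum bounds in $\omega$. Then $\E[S_e^2\mid Q,\omega]$ is the sum of the squared proportions of the equivalence classes.

Suppose first that, for some $e$, no class has more than $K/2$ elements. Then this conditional mean is at most $1/2$. By Markov's inequality, $S_e^2>0.52$ has conditional probability at most $25/26$.

Otherwise each $e$ has a majority class $J_e$, and $\sigma_{e^{(j)}}$ equals the sign of $S_e$ for every $j\in J_e$. The loops $\sum_ee^{(j_e)}$ with $j_e\in J_e$ either all bound in $\omega$ or all fail to bound. Since $p$ is bad, they fail to bound. Hence $\prod_eS_e<0$ with conditional probability $1/2$, which proves the claim.

It follows that $p$ is bad with probability at most $\delta$, and this remains true for some deterministic $Q$. A permutation of the coordinates and a translation carry this $Q$ and $p$ onto any prescribed $Q(p')$ and $p'$. We let $Y(p')$ be the image of $Y$.
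\end{proof}

Let $N_0=3(4n+1)^3$, and apply the lemma with $\delta=12^{-N_0}$. Any finite set $S$ of plaquettes of $\Z^3$ contains at least $|S|/N_0$ plaquettes with pairwise disjoint boxes. By Proposition \ref{prop:rcm}(i),
\begin{equation}\label{eq:peierls}
\phi(\text{all plaquettes of }S\text{ are bad})\le12^{-|S|}.
\end{equation}
Here $\phi$ is any subsequential weak limit of $\phi_X$ along boxes increasing to $\Z^d$. The same definitions and the same bound apply to $\T^3_L\subset\T^d_L$ and $\phi_{\T_L^d}$ when $L>5n$.

Good plaquettes can be traded for open ones, as follows.

\begin{lem}\label{lem:lift}
In $\Z^3$, or in $\T^3_L$ with $L>5n$, let $D$ be a chain of good plaquettes. Then there are indices $j(e)$ such that $D+\sum_{e\in\partial D}p_{j(e)}(e)$ differs by a boundary from a chain in $\omega$.
\end{lem}

\begin{proof}
For each $p\in D$, fix sets $J_e(p)$ as in the definition. For each link $e$ of a plaquette of $D$, choose one such plaquette $p_e\in D$ and an index $j(e)\in J_e(p_e)$.

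Let $p\in D$ and $e\in\partial p$. The sets $J_e(p)$ and $J_e(p_e)$ each have more than $K/2$ elements, so they share an index $j'$. The chain $e^{(j(e))}+e^{(j')}$ is the sum of two loops from the definition for $p_e$, and so it bounds in $\omega\cap Y(p_e)^2$. Hence $\sum_{e\in\partial p}e^{(j(e))}=\partial c_p$ for a chain $c_p\subset\omega$ within $\ell^\infty$-distance $2n$ of $p$.

Now $c_p+p+\sum_{e\in\partial p}p_{j(e)}(e)$ is a cycle contained in a box, and therefore a boundary. Sum over $p\in D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $D$ be a coordinate $2$-torus of $\T^3_L$. A dual circuit that meets $D$ an odd number of times winds around the torus, so it has at least $L$ edges. There are at most $L^36^L$ dual trails of length $L$. By \eqref{eq:peierls}, the probability that one of them is entirely bad is at most $L^32^{-L}$. Outside this event, Lemmas \ref{lem:dual} and \ref{lem:lift} give a cycle in $\omega$ homologous to $D$. By symmetry and a union bound over the coordinate $2$-tori, we obtain the bound on $\phi_{\T^d_L}(A_2)$.

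Next, let $D\subset\Z^3$ be the rectangle with boundary $\gamma=\gamma_{R,T}$. We use the FKG argument of \cite{ACCFR}. By \eqref{eq:peierls}, $\phi$-almost surely there is no infinite bad dual path. Call a dual circuit \emph{linking} if it meets $D$ an odd number of times. Such a circuit also crosses the plane of $D$ outside $D$. If its length is $\ell$, it therefore uses one of the $\ell$ outermost rings of plaquettes of $D$. So there are at most $\ell|\gamma|6^\ell$ linking circuits of length $\ell$.

Consider the event that every linking circuit contains a good plaquette, and that $p_j(e)$ is open for all $e\in\gamma$ and $j\le K$. It is a countable intersection of increasing local events. By the FKG inequality and \eqref{eq:peierls}, its probability is at least
\[
t^{K|\gamma|}\prod_{\ell\ge1}\big(1-12^{-\ell}\big)^{\ell|\gamma|6^\ell}
\ge t^{K|\gamma|}\exp\Big(-2|\gamma|\sum_{\ell\ge1}\ell2^{-\ell}\Big)=(t^Ke^{-4})^{|\gamma|}.
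\]
On this event, Lemmas \ref{lem:dual} and \ref{lem:lift} show that $\gamma$ bounds in $\omega$ almost surely.

Finally, for a fixed box $Y$, Proposition \ref{prop:rcm}(ii) and weak convergence give $\phi(\gamma\text{ bounds in }\omega\cap Y^2)\le\av{\sigma_\gamma}_\beta$. Letting $Y$ increase to $\Z^d$, we get $\av{\sigma_\gamma}_\beta\ge(t^Ke^{-4})^{2(R+T)}$.
\end{proof}

\subsection{The jump in the energy}

Near $b_c$, Proposition \ref{prop:mf} allows a mixture of ordered and disordered regions whose proportions vary continuously with $\beta$. It remains to exclude this.

Fix a new integer $K$, and let $d\ge2K+3$. For $x\in\Z^3$ and $1\le j\le K$, let $q_j(x)$ be the plaquette at $x$ spanned by $\be_{2j+2}$ and $\be_{2j+3}$. Under $\av\cdot_\beta$, define
\[
F_x:=\frac1K\sum_{j=1}^K\sigma_{q_j(x)},\qquad G(x):=\Cov(F_0,F_x).
\]
In a box, the derivative of $\av{\sigma_p}$ in $\beta$ is $\sum_{p'}\Cov(\sigma_p,\sigma_{p'})$, a sum of nonnegative terms. By Fatou's lemma, the corresponding infinite-volume sum has integral at most $1$ over $\beta>0$. Hence $G$ is summable for almost every $\beta$.

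\begin{lem}\label{lem:ir}
There is an absolute constant $A$ such that, whenever $G$ is summable,
\[
\Var F_0\le\frac A2\,\av{(F_0-F_{\be_1})^2}_\beta .
\]
\end{lem}

The proof uses reflection positivity, and is given in Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Fix $K>400A$. We claim that for large $d$, there is no $\beta$ with $2d\beta\in[1,4]$, with $G$ summable, and with $u(\beta)\in[0.1,0.6]$.

Suppose that such $\beta$ exist along a sequence $d\to\infty$. Consider the cell at the origin spanned by $\be_1,\be_4,\ldots,\be_{2K+3}$. By Remark \ref{rem:inf} and Lemma \ref{lem:max}, along a subsequence its plaquette variables converge in law to a mixture of the $\pi_m$, where the random variable $m^4$ lies in $\{0\}\cup[0.65,1]$. Its mean is $\lim u(\beta)\in[0.1,0.6]$, so $\Var(m^4)\ge0.05^2=1/400$.

The $2K$ plaquettes in $F_0$ and $F_{\be_1}$ have no links in common. Under $\pi_m$ they are therefore independent, with mean $m^4$. In the limit, $\Var F_0\ge\Var(m^4)$ and $\E(F_0-F_{\be_1})^2\le2/K$. Lemma \ref{lem:ir} now gives $\Var(m^4)\le A/K<1/400$. This contradiction proves the claim.

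By Remark \ref{rem:inf} and Lemma \ref{lem:max}, $u(b/2d)\to0$ for $b<b_c$, while $\liminf u(b/2d)\ge0.65$ for $b>b_c$. Since $u$ is nondecreasing, $\beta_d:=\inf\{\beta:u(\beta)>0.6\}$ satisfies $2d\beta_d\to b_c\in(1,4)$. For large $d$, the claim gives $u(\beta)<0.1$ for almost every $\beta$ slightly below $\beta_d$. Hence $u(\beta_d-)\le0.1$ and $u(\beta_d+)\ge0.6$.
\end{proof}

\section{Discussion}

Giant cycles connected the free energy of the gauge theory to the behavior of large Wilson loops, and so fixed the deconfinement point to leading order. Several questions remain.

\begin{itemize}
\item Conjecture \ref{conj} is open. In Lemma \ref{lem:count} we lose the factor $(1-a)^{8d}$, and in Lemma \ref{lem:good} we lose the factor $1-1/n$. Removing these losses seems to require a lower bound on the surface tension between the ordered and disordered phases.

\item We made no attempt to estimate $d_0$. The arguments say nothing about $d=4$, where the transition is expected at the self-dual point.

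\item For independent plaquettes we have found the threshold only up to a factor of $2$. Its exact constant should be determined by the rank of the boundary matrix, which would take over the role of the free energy.

\item The pinning argument does not depend much on the gauge group. The proofs of both Wilson loop laws, however, use the FKG inequality for a random plaquette complex. We know of no such representation for nonabelian groups.
\end{itemize}

\appendix
\section{Reflection positivity and the proof of Lemma~\ref{lem:ir}}\label{app}

Let $\widehat G(k)=\sum_{x\in\Z^3}G(x)e^{ik\cdot x}$. This function is continuous, nonnegative, and invariant under the symmetries of the cube. We derive monotonicity properties for it, as is done for the spin two-point function in \cite[Section 5]{ADC}.

Let $\vartheta$ be the reflection of $\Z^d$ in a hyperplane $x_1=h$ with $h\in\frac12\Z$, or in a hyperplane $x_1-x_2=h$ with $h\in\Z$. It maps $F_x$ to $F_{\vartheta x}$. Let $f$ be a linear combination of the variables $F_x-u(\beta)$, with all $x$ in one closed half-space of $\vartheta$. We claim that
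\begin{equation}\label{eq:rp}
\av{f\cdot\vartheta\bar f}_\beta\ge0 .
\end{equation}
It suffices to check this in a $\vartheta$-invariant box; compare \cite{OS}. If $h\notin\Z$, the links that cross the hyperplane are pairwise disjoint. We set them to $1$ by gauge transformations, that is, by flipping all the links at suitable vertices. This changes no plaquette variable. In the other cases no link crosses the hyperplane, and we condition on the links lying in it.

In all cases, a plaquette with vertices strictly on both sides now has $\sigma_p=w\cdot\vartheta w$, where $w$ is a product of one or two links on one side. The remaining factors of the Gibbs weight are constant or come in reflected pairs. Expanding each $e^{\beta w\cdot\vartheta w}$ in a power series writes the left side of \eqref{eq:rp} as a positive combination of squared moduli. This proves the claim.

Fix $k_2,k_3$, and put $c_r=\sum_{y,z}G(r,y,z)e^{i(k_2y+k_3z)}$, so that $c_{-r}=c_r$. Apply \eqref{eq:rp}, with $h=0$ and $h=-1/2$, to
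\[
f=\sum_{r\ge0}\ \sum_{|y|,|z|\le N}a_re^{i(k_2y+k_3z)}\big(F_{(r,y,z)}-u(\beta)\big),
\]
where $(a_r)$ has finite support. Dividing by $(2N+1)^2$ and letting $N\to\infty$ shows that the matrices $(c_{r+r'})_{r,r'\ge0}$ and $(c_{r+r'+1})_{r,r'\ge0}$ are positive semidefinite. By Stieltjes' theorem, $c_r=\int\lambda^{|r|}\,d\mu(\lambda)$ for a positive measure $\mu$ on $[0,\infty)$. Since $c_r\to0$, this measure is carried by $[0,1)$. Therefore
\[
\widehat G(k)=\int\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos k_1)}\,d\mu(\lambda),
\]
and we conclude:
\begin{enumerate}
\item[(1)] For $k_1\in[0,\pi]$, the function $\widehat G(k)$ is nonincreasing in $k_1$, and $(1-\cos k_1)\widehat G(k)$ is nondecreasing in $k_1$.
\end{enumerate}

Next put $G^*(k)=\widehat G(k)+\widehat G(k+(\pi,\pi,0))$. This is twice the Fourier sum of $G$ over the points with $x_1+x_2$ even. Write these points as $x=(y+r,y-r,z)$, so that $k\cdot x=r(k_1-k_2)+y(k_1+k_2)+zk_3$. The reflections in $x_1-x_2=0$ and $x_1-x_2=-1$ fix $y$ and $z$, and send $r$ to $-r$ and $-r-1$, respectively. So the same argument gives:
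\begin{enumerate}
\item[(2)] For fixed $k_1+k_2$ and $k_3$, the function $G^*(k)$ is nonincreasing in $|k_1-k_2|\in[0,\pi]$.
\end{enumerate}

Suppose that $k_1,k_2,k_3\ge0$ and $k_1+k_2+k_3\le\pi/2$. By (2), and then by (1) in the first two coordinates,
\[
\widehat G(k_1+k_2,0,k_3)\le G^*(k_1+k_2,0,k_3)\le G^*(k)\le2\widehat G(k).
\]
Repeating this with the first and third coordinates, and using (1), we find that $s:=\widehat G(\pi/2,0,0)$ is at most $4\widehat G(k)$ throughout this simplex. Hence, for an absolute constant $c>0$,
\[
\frac12\av{(F_0-F_{\be_1})^2}_\beta=\int_{[-\pi,\pi]^3}(1-\cos k_1)\,\widehat G(k)\,\frac{dk}{(2\pi)^3}\ge cs .
\]
On the other hand, (1) and symmetry give, for every nonzero $k\in[-\pi,\pi]^3$,
\[
\widehat G(k)\le\widehat G(\|k\|_\infty,0,0)\le s\max\Big\{1,\frac1{1-\cos\|k\|_\infty}\Big\}.
\]
The right side is integrable in three dimensions. So $\Var F_0=G(0)\le c's$ for an absolute constant $c'$, and the lemma holds with $A=c'/c$. \qed

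\end{document}
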